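# Multifractality of the current in critical planar percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the electric current through critical site percolation on the triangular lattice. Since 1985 it has been predicted that the moments $\sum_e i_e^q$ of the current are governed by an infinite hierarchy of distinct exponents, which decrease to the dimension of the red bonds as $q\to\infty$. We prove that any two of these moments are separated by a power of the system size, that all their growth exponents exceed $3/4$, and that the exponents tend to $3/4$. The results hold in mean for the current across a box, and almost surely on the incipient infinite cluster. The lower bound comes from bottlenecks arranged in series on many scales. The upper bound comes from an oscillation estimate for the stream function, combined with the recently established compactness of critical clusters in the resistance metric.

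## 1. Introduction

### 1.1 Definition of the model

We realise the triangular lattice as $\mathbb Z^2$ with edges in the directions $(1,0)$, $(0,1)$ and $(1,-1)$. Under $\mathbf P$, each site is independently open or closed with probability $1/2$. An edge is *open* if both its endpoints are, and each open edge is a unit resistor. Write $|x|$ for the supremum norm, $\Lambda_n=[-n,n]^2$ and $\Lambda_n(z)=z+\Lambda_n$.

Let $\mathcal C_L$ be the event that $\Lambda_L$ has an open horizontal crossing. It has probability $1/2$. On $\mathcal C_L$, attach electrodes to the left and right sides of $\Lambda_L$ and pass a unit current between them, through the open edges of $\Lambda_L$. Let $i_e\in[0,1]$ be the magnitude of the current in the edge $e$. For $q\ge0$, set
$$
M_q(L):=\sum_{e:\,i_e>0}i_e^q,\qquad m_q(L):=\mathbf E\big[M_q(L)\,\big|\,\mathcal C_L\big],
$$
and
$$
\zeta^-(q):=\liminf_{L\to\infty}\frac{\log m_q(L)}{\log L},\qquad \zeta^+(q):=\limsup_{L\to\infty}\frac{\log m_q(L)}{\log L}.
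$$
Thus $M_0$ counts the edges that carry current, $M_2$ is the effective resistance, and $M_4$ governs the noise in the resistance. As $q\to\infty$ with $L$ fixed, $M_q$ decreases to the number of *red* edges, which carry the whole current.

### 1.2 The predicted hierarchy of exponents

For most observables at a critical point, the exponent of the $q$th moment is affine in $q$. Rammal, Tannous, Breton and Tremblay [20] and de Arcangelis, Redner and Coniglio [11] predicted that the current is an exception: each moment should have its own exponent. This became one of the standard examples of multifractality. It is supported by hierarchical models [11], expansions about dimension six [19, 22] and simulations (see [2] and its references).

Assuming power laws, Blumenfeld, Meir, Aharony and Harris [7] showed that the exponent is convex and monotone in $q$. They identified its value at $q=\infty$ with Coniglio's red bond dimension [9], which is $3/4$ in the plane. That identification requires exchanging the limits $q\to\infty$ and $L\to\infty$, and was questioned by Batrouni, Hansen and Nelkin [3].

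Rigorous results concern particular members of the hierarchy. The dimension $3/4$ follows from the four-arm exponent of Smirnov and Werner [21]. The dimension of the backbone, on which the current lives, was found by Nolin, Qian, Sun and Zhuang [18]. Đanković, Markering, Miller and Yuan [12] recently obtained the scaling limit of the resistance metric, and with it the existence of the exponent for $q=2$. By work of Miller and Yuan [15], this exponent lies in $[3/4,4/3]$. To our knowledge, earlier results exclude neither a hierarchy that is constant from some $q$ onwards, nor one whose limit is larger than $3/4$.

### 1.3 The main result

**Theorem 1.1.** *The following statements hold.*

*(a) There is a constant $c>0$ such that $\zeta^-(q)\ge\frac34+c\,2^{-q}$ for every $q\ge0$.*

*(b) $\lim_{q\to\infty}\zeta^+(q)=\frac34$.*

*(c) For every $0\le q<q'$ there is an $\varepsilon>0$ such that $m_{q'}(L)\le L^{-\varepsilon}m_q(L)$ for all large $L$. In particular, $\zeta^-$ and $\zeta^+$ are strictly decreasing on $[0,\infty)$.*

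The gaps $\zeta^\pm(q)-\zeta^\pm(q+1)$ are therefore positive and tend to zero, so no affine law describes the high moments.

**Remark 1.2.** Let $N_\alpha$ be the number of edges with $i_e\ge L^{-\alpha}$. Then $M_{2/\alpha}\le N_\alpha+C$ and $N_\alpha\le L^{q\alpha}M_q$. Hence the lower growth exponent of $\mathbf E[N_\alpha\mid\mathcal C_L]$ exceeds $3/4$ for every $\alpha>0$, while the upper one tends to $3/4$ as $\alpha\downarrow0$.

**Remark 1.3.** For $q>1$, replace Ohm's law by $V=I^{q-1}$. The resistance of the box is then the minimum of $\sum_e|\theta(e)|^q$ over unit flows $\theta$, and so is at most $M_q$. We prove the lower bound for this minimum. Thus (a) and (b) also hold for nonlinear resistors, in agreement with the limit predicted by Blumenfeld and Aharony [6].

### 1.4 Comment on the method

Part (c) follows from (a), (b) and Hölder's inequality.

For (a), call a small box a bottleneck if every open crossing must traverse it. Bottlenecks add in series, and counting them gives the exponent $3/4$. Two boxes in parallel also form a bottleneck, at the price of a factor $2^{-q}$. Such pairs occur on every scale, and pairs on different scales are disjoint. Using $J$ scales therefore gains a factor of order $2^{-q}J$, which can be iterated once $J$ is large. The picture is that of the hierarchical model in [11]. Strict inequalities between other percolation exponents have been obtained by accumulating gains over scales in [4, 10].

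For (b), we follow the oscillation of the stream function (the planar conjugate potential of [8]) through concentric annuli. Unless an annulus is crossed by four alternating arms, the oscillation drops by a factor that depends only on a ratio of two resistances. This is proved with Moser's logarithmic test function [16]. The ratio is tight as a consequence of [12], which is used nowhere else. For large $q$, every annulus without four arms then contributes very little to the $q$th moment.

Throughout, flows are represented by random paths, as in [5] and [14, Chapter 3].

### 1.5 An extension to the incipient infinite cluster

Let $\nu:=\lim_{R\to\infty}\mathbf P(\,\cdot\mid 0\leftrightarrow\partial\Lambda_R)$ be Kesten's incipient infinite cluster measure [13a]. By a *current from $0$ to infinity* we mean any pointwise limit point, as $R\to\infty$, of the unit currents from $0$ to $\partial\Lambda_R$. Given such a current, let $M_q^\infty(L)$ be the sum of $i_e^q$ over the edges of $\Lambda_L$ with $i_e>0$.

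**Theorem 1.4.** *$\nu$-almost surely, statements (a), (b) and (c) of Theorem 1.1 hold with $m_q(L)$ replaced by $M^\infty_q(L)$, simultaneously for all $q$ and $q'$. The constants $c$ and $\varepsilon$ are deterministic.*

### 1.6 What remains open

We do not prove that $\zeta^-(q)=\zeta^+(q)$ for general $q$. Part (c) is formulated so that it does not need this. We also obtain no rate of convergence in (b), and we do not treat negative moments.

### 1.7 Outline and conventions

Section 2 contains the lower bound and Section 3 the oscillation estimate. Theorem 1.1 is proved in Section 4 and Theorem 1.4 in Section 5.

Paths are self-avoiding lattice paths, also viewed as curves. A rectangle with non-integer corners stands for the largest lattice rectangle inside it. The letters $c,C$ denote positive constants that may change from line to line. In Section 2 they do not depend on $q$.

Let $\pi(n,N)$ be the probability that four arms of alternating colours join $\partial\Lambda_n$ to $\partial\Lambda_N$, with $\pi(n,n):=1$. Besides the Russo–Seymour–Welsh (RSW) estimates and the Harris and BK inequalities, we use the following facts [13b, 21]; see [17, Sections 4 and 5].

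* **(F1)** For $1\le l\le m\le n$, we have $c\,\pi(l,m)\pi(m,n)\le\pi(l,n)\le C\pi(l,m)\pi(m,n)$. The same holds for the one-arm probability.
* **(F2)** For $\varepsilon>0$ and $1\le n\le N$, we have $c_\varepsilon(n/N)^{5/4+\varepsilon}\le\pi(n,N)\le C_\varepsilon(n/N)^{5/4-\varepsilon}$.
* **(F3)** An open path joins $\partial\Lambda_n$ to $\partial\Lambda_N$ within a half-plane with probability at most $C(n/N)^{1/4}$. (The exponent is $1/3$.)
* **(F4)** Requiring the four arms to be well separated, and to land in prescribed macroscopic arcs of the two boundaries, changes $\pi(n,N)$ by a bounded factor. Such arms can be prolonged through disjoint corridors of bounded aspect ratio at a further bounded cost.

Finally, an electric current has no cycles. A unit current is therefore the mean of a random path $\gamma$ from source to sink, with $P(e\in\gamma)=i_e$. Here and below, $P$ refers to auxiliary randomness, the percolation configuration being fixed.

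## 2. Lower bound on the moments

Fix $q\ge1$. For a box $Q$, define
$$
\rho(Q):=\min_\gamma\sum_eP(e\in\gamma)^q,
$$
where $\gamma$ ranges over random open horizontal crossings of $Q$, and $\rho(Q):=\infty$ if there is no crossing. By path decomposition, this is the minimum appearing in Remark 1.3, and $M_q(L)\ge\rho(\Lambda_L)$ on $\mathcal C_L$.

For $n\ge100$, let $S_n$ be the event that there exist:

* an open horizontal crossing of $[-3n,3n]\times[-n/4,n/4]$;
* closed horizontal crossings of both rectangles $\pm([-n,n]\times[n/2,n])$, which we call *walls*;
* closed vertical crossings of both rectangles $\pm([-n/4,n/4]\times[n/2,3n])$.

Then $S_n\subseteq\mathcal C_n$, and $\inf_n\mathbf P(S_n)>0$ by RSW. The purpose of this section is to prove the following.

**Theorem 2.1.** *There are constants $p_0,c_*>0$ such that, for every $q\ge1$ and all $L$ large enough (depending on $q$),*
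$$
\mathbf P\Big(S_L\cap\big\{\rho(\Lambda_L)\ge L^{3/4+c_*2^{-q}}\big\}\Big)\ge p_0 .
$$

A box $Q\subseteq\Lambda_N$ is a *bottleneck* of $\Lambda_N$ if every open horizontal crossing of $\Lambda_N$ contains a horizontal crossing of $Q$. For disjoint bottlenecks $Q_1,\dots,Q_k$, the definition of $\rho$ gives
$$
\rho(\Lambda_N)\ge\rho(Q_1)+\dots+\rho(Q_k).\tag{2.1}
$$
We will repeatedly use a fact from plane topology:

**(T)** If a path contains no horizontal crossing of a box $Q$, then some continuous curve in $Q$ joins the top of $Q$ to the bottom and avoids the path.

### 2.1 Gadgets and connectors

A *gadget of size $n$* is an event $E=S_n\cap H$, where $H$ is determined by the sites of $\Lambda_{3n/2}$. Its *core* is $\Lambda_n$. Its *open pads* are $\pm([2n,3n]\times[-n/4,n/4])$, and its *closed pads* are $\pm([-n/4,n/4]\times[2n,3n])$. We write $z+E$ for the translated event.

Call an event $G$ *compatible* with $z+E$ if it is increasing in the sites of the translated open pads, decreasing in those of the translated closed pads, and does not depend on the other sites of $\Lambda_{3n}(z)$. In that case,
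$$
\mathbf P\big((z+E)\cap G\big)\ge\mathbf P(E)\,\mathbf P(G).\tag{2.2}
$$
Indeed, given all sites outside the pads, both events are monotone in the same way, so Harris' inequality applies. The two conditional probabilities depend on disjoint sets of sites, and (2.2) follows by averaging.

For $N\ge200n$ and $z\in\Lambda_{N/8}$, let $F_z$ be the event that the following paths exist, each avoiding $\Lambda_{3n}(z)$ except for the pad in which it starts.

* Each open pad at $z$ has an open vertical crossing, joined by an open path in $[-3N,3N]\times[-N/4,N/4]$ to the corresponding end of this rectangle.
* The upper closed pad has a closed horizontal crossing, joined by a closed path in $[-N/4,N/4]\times[-N/4,3N]$ to the top of this rectangle. The symmetric statement holds for the lower closed pad.
* The two walls required by $S_N$ exist.

This event is compatible with $z+E$. Applying (F4) between $\partial\Lambda_{4n}(z)$ and $\partial\Lambda_{N/16}(z)$, with arms landing near the midpoints of the sides, gives
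$$
\mathbf P(F_z)\ge c\,\pi(n,N).\tag{2.3}
$$

On $(z+E)\cap F_z$, the paths of the gadget meet the crossings of the pads. Hence $S_N$ holds, and the two walls of the gadget are joined by closed paths to the top and bottom of $\Lambda_N$. Consequently, **$\Lambda_n(z)$ is a bottleneck of $\Lambda_N$**. Otherwise, the curve given by (T) would meet both walls, and would complete a vertical crossing of $\Lambda_N$ disjoint from a horizontal one.

### 2.2 Gadgets in series

Put $g(n,N):=(N/n)^2\pi(n,N)$. For a gadget $E$ of size $n$, let $Z(E,N)$ be the number of $z\in10n\mathbb Z^2\cap\Lambda_{N/8}$ for which $(z+E)\cap F_z$ occurs. It is essential that the probability bound in the next lemma does not depend on $\mathbf P(E)$.

**Lemma 2.2.** *There is a constant $c_1>0$ such that, if $N\ge200n$ and $\mathbf P(E)g(n,N)\ge1$, then*
$$
\mathbf P\big(Z(E,N)\ge c_1\mathbf P(E)\,g(n,N)\big)\ge c_1 .
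$$

*Proof.* Write $p=\mathbf P(E)$, $g=g(n,N)$ and $Z=Z(E,N)$. By (2.2) and (2.3), $\mathbf EZ\ge c\,pg$.

The event $F_z$ gives four alternating arms from $\partial\Lambda_{4n}(z)$ to $\partial\Lambda_{N/2}(z)$. So each $z$ is counted with probability at most $Cp\,\pi(n,N)$.

Suppose that two sites $z,w$ at distance $d\ge10n$ are both counted. Then $z+E$ and $w+E$ occur. Moreover, there are four arms between radii $4n$ and $2d/5$ around each of $z$ and $w$, and between radii $2d$ and $N/2$ around $z$. These five events are independent. By (F1) and (F2), their intersection has probability at most
$$
Cp^2\pi(n,d)^2\pi(d,N)\le Cp^2\pi(n,N)^2(N/d)^{3/2}.
$$
The sum of $(N/d)^{3/2}$ over $w$ is at most $C(N/n)^2$. Therefore $\mathbf EZ^2\le Cpg+Cp^2g^2\le Cp^2g^2$, and the Paley–Zygmund inequality completes the proof. ∎

Decrease $c_1$ so that $\mathbf P(S_n)\ge c_1$ for all $n\ge100$, and set $p_0:=c_1/2$. Write $\mathcal P(n,u)$ for the statement
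$$
\mathbf P\big(S_n\cap\{\rho(\Lambda_n)\ge u\}\big)\ge p_0 .
$$
The event here is a gadget. Since $Z\ge1$ implies $S_N$, Lemma 2.2 and (2.1) show that
$$
\mathcal P(n,u)\ \Longrightarrow\ \mathcal P\big(N,\,c_1p_0\,g(n,N)\,u\big)\tag{2.4}
$$
whenever $N\ge200n$ and $p_0\,g(n,N)\ge1$.

### 2.3 Gadgets in parallel

**Lemma 2.3.** *There is a constant $c_2>0$ with the following property. If $\mathcal P(n,u)$ holds and $m:=100n$, then there is a gadget $B$ of size $m$ with $\mathbf P(B)\ge c_2$ such that:*

*(i) on $B$, we have $\rho(\Lambda_m)\ge2^{-q}u$;*

*(ii) if $(z+B)\cap F_z$ occurs, then no box $\Lambda_k(w)$ with $k\le n$ that meets $\Lambda_m(z)$ is a bottleneck of $\Lambda_N$.*

*Proof.* Let $E:=S_n\cap\{\rho(\Lambda_n)\ge u\}$, $z_\pm:=(0,\pm10n)$ and $I:=[-n/4,n/4]$. Let $G$ be the event that the following crossings exist, together with crossings of the mirror images of these rectangles in both coordinate axes:

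* an open vertical crossing of $[2n,3n]\times(10n+I)$, and an open horizontal crossing of $[2n,150n]\times(10n+I)$;
* an open vertical crossing of $[125n,150n]\times[-25n,25n]$, and an open horizontal crossing of $[125n,300n]\times[-25n,25n]$;
* closed horizontal crossings of $I\times[7n,8n]$, $I\times[12n,13n]$ and $[-100n,100n]\times[50n,100n]$;
* closed vertical crossings of $I\times[-8n,8n]$ and $I\times[12n,300n]$.

The rectangles with open crossings are disjoint from those with closed crossings, so $\mathbf P(G)\ge c$ by RSW. They meet $\Lambda_{3n}(z_\pm)$ only in pads of the appropriate colour. Two applications of (2.2) show that $G':=G\cap(z_++E)\cap(z_-+E)$ has probability at least $c_2:=c\,p_0^2$.

Let $H$ be the event that:

* $\rho(\Lambda_m)\ge2^{-q}u$;
* both rectangles $[-150n,150n]\times(\pm10n+I)$ have open horizontal crossings;
* both rectangles $\pm([125n,150n]\times[-25n,25n])$ have open vertical crossings.

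Then $B:=S_m\cap H$ is a gadget satisfying (i). We claim that $G'\subseteq B$. The required crossings are obtained by concatenation, so only the bound on $\rho$ needs proof.

On $G'$, closed paths join the top of $\Lambda_m$ to the upper wall at $z_+$, the lower wall at $z_+$ to the upper wall at $z_-$, and the lower wall at $z_-$ to the bottom of $\Lambda_m$. By (T), every open horizontal crossing of $\Lambda_m$ contains a horizontal crossing of $\Lambda_n(z_+)$ or of $\Lambda_n(z_-)$. For a random crossing $\gamma$, one of these alternatives has probability at least $1/2$. Conditioning on it yields a random crossing $\gamma'$ of the corresponding core with $P(e\in\gamma')\le2P(e\in\gamma)$. Thus $\sum_eP(e\in\gamma)^q\ge2^{-q}u$, which proves the claim.

For (ii), a box as in the statement lies inside $\Lambda_{102n}(z)$. It misses at least one of the two horizontal crossings in $z+H$. Combine that crossing with the vertical crossings in $z+H$, the two ends of the open crossing in $z+S_m$, and the open paths of $F_z$. This gives an open horizontal crossing of $\Lambda_N$ that avoids the box. ∎

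### 2.4 Proof of Theorem 2.1

By (F2), we can fix $K_0\ge200$ such that $\min(p_0,c_2)\,g(n,N)\ge1$ whenever $N\ge K_0n$. Put $K_1:=100K_0$. We first show that, for some $c_3>0$, all $J\ge1$ and all $N\ge K_1^{J+1}n$,
$$
\mathcal P(n,u)\ \Longrightarrow\ \mathcal P\big(N,\,c_3\,2^{-q}J\,g(n,N)\,u\big).\tag{2.5}
$$

For $1\le j\le J$, let $n_j:=K_1^jn$ and $m_j:=100n_j$. By (2.4) and Lemma 2.3, there is a gadget $B_j$ of size $m_j$ and probability at least $c_2$, on which
$$
\rho(\Lambda_{m_j})\ge2^{-q}c_1p_0\,g(n,n_j)\,u .
$$
Call $j$ *successful* if $Z(B_j,N)\ge c_1c_2\,g(m_j,N)$. By Lemma 2.2, each $j$ is successful with probability at least $c_1$. Hence, with probability at least $c_1/2=p_0$, at least $c_1J/2$ indices are successful. On this event $S_N$ holds.

The cores counted by the variables $Z(B_j,N)$ are all bottlenecks, and they are pairwise disjoint. For a single $j$, disjointness follows from the spacing of the grid. For $i<j$, it follows from Lemma 2.3(ii), since $m_i\le n_j$. By (F1) and (F2), $g(n,n_j)g(m_j,N)\ge c\,g(n,N)$. So each successful $j$ contributes at least $c\,2^{-q}g(n,N)u$ to the right-hand side of (2.1). This proves (2.5).

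Let $C_0\ge1$ satisfy $g(l,n)\le C_0\,g(l,m)g(m,n)$ for all $l\le m\le n$. Take $J:=\lceil2C_02^q/c_3\rceil$ and $K:=K_1^{J+1}$, so that $\log K\le C2^q$. The statement $\mathcal P(100,u_0)$ holds for some $u_0=u_0(q)>0$, because $\rho(\Lambda_{100})$ is deterministically bounded below.

For large $L$, let $k:=\lfloor\log_K(L/100)\rfloor$, and apply (2.5) along the scales $100,100K,\dots,100K^{k-1},L$. We obtain $\mathcal P(L,2^kg(100,L)u_0)$. By (F2),
$$
2^kg(100,L)\,u_0=L^{3/4+\log2/\log K+o(1)},
$$
and the theorem follows. ∎

## 3. Decay of the current across annuli

A *potential in $\Lambda_R$* is a function $V$ on the open sites of $\Lambda_R$ that is harmonic, for the graph of open edges, at each open site of $\Lambda_{R-1}$. For an oriented edge $e=(x,y)$, put $dV(e):=V(x)-V(y)$ if $e$ is open, and $dV(e):=0$ otherwise.

For a function $f$ on the triangular faces, let $\nabla f(e)$ be its value to the left of $e$ minus its value to the right. An edge is *inner* if it borders two triangles of $\Lambda_R$. Since $dV$ has zero divergence in $\Lambda_{R-1}$, there is a *stream function* $\psi$ on the triangles of $\Lambda_R$ with $\nabla\psi=dV$ on inner edges. It is unique up to an additive constant. For $r\le R$, let
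$$
A_r(V):=\max\psi-\min\psi,
$$
the extrema being taken over the triangles of $\Lambda_r$. The main result of this section is as follows.

**Theorem 3.1.** *For every $\varepsilon\in(0,1/2)$ there are $q,C<\infty$ with the following property. For each $D\ge1$ there is a random variable $Y_D\in[0,1]$, determined by the sites of $\Lambda_{D-1}$, such that*
$$
\mathbf E\big[Y_D^q\big]\le CD^{-5/4+\varepsilon},
$$
*and such that $|dV(e)|\le Y_DA_D(V)$ for every potential $V$ in $\Lambda_D$ and every edge $e$ at the origin.*

### 3.1 A deterministic estimate

Let $R=Kr$ with $K\ge20$. Define
$$
\mathcal R:=\min_\gamma\sum_eP(e\in\gamma)^2,
$$
where $\gamma$ ranges over random open paths from $\partial\Lambda_{2r}$ to $\partial\Lambda_{3r}$ within $\{2r\le|x|\le3r\}$.

A function $\varphi$ on triangles is *admissible* if:

* $\varphi=1$ on triangles with a vertex in $\Lambda_{4r}$, and $\varphi=0$ on triangles with a vertex outside $\Lambda_{R-1}$;
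* there is a connected, possibly empty, set $W$ of closed sites in $\{4r<|x|<R\}$ such that every non-open edge with $\nabla\varphi\ne0$ has an endpoint in $W$.

Let $\mathcal E$ be the infimum of $\sum_{e\text{ open}}\nabla\varphi(e)^2$ over admissible $\varphi$. Minima over empty sets are infinite. Set
$$
X(r):=1-\tfrac12\exp\big(-\sqrt{\mathcal E/\mathcal R}\,\big),
$$
with $X(r):=1$ if $\mathcal E=\infty$. This variable lies in $[1/2,1]$ and is determined by the sites with $2r\le|x|<R$.

**Proposition 3.2.** *Every potential $V$ in $\Lambda_R$ satisfies $A_r(V)\le X(r)A_R(V)$.*

*Proof.* We may assume that $A_R(V)=1$, that $0\le\psi\le1$, and that an admissible $\varphi$ exists. Edges at closed sites are not open, so $\psi$ is constant on the triangles with a vertex in $W$. Replacing $(V,\psi)$ by $(-V,1-\psi)$ if necessary, we assume that this constant is at least $1/2$.

Let $\mu$ be the minimum of $\psi$ on $\Lambda_r$. We may also assume that $\mu<1/2<\max_{\Lambda_r}\psi$, since otherwise $A_r(V)\le1/2$. For $\delta>0$, put
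$$
h(s):=\Big(\frac1{s+\delta}-\frac1{1/2+\delta}\Big)_+,\qquad \ell(s):=\log\big(\min(s,1/2)+\delta\big).
$$

*Upper bound on the energy of $\ell(\psi)$.* Let $w:=\varphi^2h(\psi)$, extended by zero outside $\Lambda_R$. Across a non-open edge, either both $\varphi$ and $\psi$ are unchanged, or the edge has an endpoint in $W$ and $h(\psi)=0$ on both sides. Thus $\nabla w$ is a divergence-free flow supported on the open edges of $\Lambda_{R-1}$. It is therefore orthogonal to $dV$:
$$
\sum_{e\text{ open}}\nabla\psi(e)\nabla w(e)=0.\tag{3.1}
$$

We claim that each term is at most $\nabla\varphi(e)^2$. Let $\psi$ take the values $s>t$ on the two sides of $e$, and let $\alpha,\beta$ be the corresponding values of $\varphi$. The term equals $(s-t)(\alpha^2h(s)-\beta^2h(t))$, which is non-positive if $h(s)=0$. Otherwise $s-t=(s+\delta)(t+\delta)(h(t)-h(s))$. Moreover,
$$
\big(h(t)-h(s)\big)\big(\alpha^2h(s)-\beta^2h(t)\big)=h(s)h(t)(\alpha-\beta)^2-\big(\alpha h(s)-\beta h(t)\big)^2.
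$$
Since $(s+\delta)h(s)\le1$ and $(t+\delta)h(t)\le1$, the claim follows.

For edges of $\Lambda_{3r}$ we have $\alpha=\beta=1$. As $-h'=(\ell')^2$, the Cauchy–Schwarz inequality shows that the term is then at most $-(\ell(s)-\ell(t))^2$. So (3.1) gives
$$
\sum_{e\subseteq\Lambda_{3r}}\big(\nabla(\ell\circ\psi)(e)\big)^2\le\sum_{e\text{ open}}\nabla\varphi(e)^2.\tag{3.2}
$$

*Lower bound on the same energy.* Let $s\in(\mu,1/2)$ not be a value of $\psi$. Let $\Gamma_s$ be the set of inner edges, oriented so that $\psi>s$ on their left and $\psi<s$ on their right. These edges are open, and $V$ decreases strictly along them. At each site of $\Lambda_{R-1}$, as many of them enter as leave. Since $\Gamma_s$ contains an edge of $\Lambda_r$, it contains a path from $\Lambda_r$ to $\partial\Lambda_R$. In particular, it contains an open crossing of $\{2r\le|x|\le3r\}$.

Choose $s$ at random with density $\ell'(s)/\Delta$ on $(\mu,1/2)$, where $\Delta:=\ell(1/2)-\ell(\mu)$. The resulting random crossing uses $e$ with probability at most $|\nabla(\ell\circ\psi)(e)|/\Delta$. Hence the left-hand side of (3.2) is at least $\Delta^2\mathcal R$.

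Letting $\delta\downarrow0$, we obtain
$$
\mu\ge\tfrac12\exp\Big(-\Big(\mathcal R^{-1}\sum_{e\text{ open}}\nabla\varphi(e)^2\Big)^{1/2}\Big).
$$
Finally $A_r(V)\le1-\mu$, and we take the infimum over $\varphi$. ∎

### 3.2 Comparison of the two resistances

We need the following part of [12, Theorem 1.1 and Corollary 1.2]. Here $\operatorname{Res}$ denotes the effective resistance within a cluster of the box.

**Theorem 3.3** (Đanković, Markering, Miller and Yuan). *There is a sequence $a_n\to\infty$ with the following property. For each $m$, take the cluster of $m$th largest diameter in an $n\times n$ box, equipped with the metric $\operatorname{Res}/a_n$ and the embedding $x\mapsto x/n$. It converges in law to a compact metric space with a continuous map into the plane, in the Gromov–Hausdorff topology for spaces equipped with such maps.*

We use only two consequences of this convergence: the covering numbers are tight, and the embeddings are equicontinuous in probability.

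**Proposition 3.4.** *For every $K\ge20$ and $\delta>0$ there is a $T<\infty$ such that, for all large $r$,*
$$
\mathbf P\big(X(r)>1-\tfrac12e^{-T}\big)\le\pi(5r,Kr/2)+\delta .
$$

*Proof.* Consider the open clusters of $\Lambda_R$, where $R=Kr$, and put $a:=a_{2R+1}$. Call a cluster *large* if its diameter is at least $r/10$. By RSW and BK, the number of clusters of either colour with such a diameter is tight.

By Theorem 3.3, we can therefore choose $\eta\in(0,1)$, then $k_1$, and then $k_2$, so that for all large $r$ the following hold with probability at least $1-\delta$. We write $b:=4k_1^2/\eta$.

1. If $x,y$ lie in the same large cluster and $\operatorname{Res}(x,y)\le\eta a$, then $|x-y|\le r/10$.
2. The large clusters can be partitioned into a total of at most $k_1$ *coarse cells*, each of resistance diameter at most $\eta a/16$.
3. They can also be partitioned into a total of at most $k_2$ *fine cells*, each of resistance diameter at most $a/(4b)$.

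Suppose that these statements hold, and that four alternating arms do not cross $\mathcal A:=\{5r\le|x|\le R/2\}$. We will show that $\mathcal E\le9k_2^2\,\mathcal R$, so that $T:=3k_2$ works.

*Step 1: long paths have large energy.* Let $U,U'$ be sets of sites at distance at least $r/2$. We build a cut-off function from the covering, in the manner of [1].

Take coarse cells $P_1,P_2$ of the same cluster that contain points $x\in U$ and $y\in U'$, respectively. By 1, $\operatorname{Res}(x,y)>\eta a$. So there is a function $v$ with $v(x)=1$, $v(y)=0$ and Dirichlet energy at most $1/(\eta a)$. The square of an increment of $v$ is at most the energy times the resistance between the two points. Hence $v\ge3/4$ on $P_1$ and $v\le1/4$ on $P_2$. Let $f_{P_1,P_2}$ be $2v-1/2$ truncated to $[0,1]$.

On each cluster meeting both $U$ and $U'$, put $f:=\max_{P_1}\min_{P_2}f_{P_1,P_2}$. On every other cluster, take $f$ to be a suitable constant. Then $f=1$ on the open sites of $U$, $f=0$ on those of $U'$, and $f$ has energy at most $4k_1^2/(\eta a)=b/a$. By Cauchy–Schwarz, any random open path $\gamma$ in $\Lambda_R$ satisfies
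$$
P(\gamma\text{ meets }U\text{ and }U')\le\sum_eP(e\in\gamma)|df(e)|\le\Big(\frac ba\sum_eP(e\in\gamma)^2\Big)^{1/2}.\tag{3.3}
$$
In particular, $\mathcal R\ge a/b$.

*Step 2: links.* Call two sites $x,y$ of a large cluster *linked* if $\operatorname{Res}(x,y)\le a/(4b)$. Linked sites are within distance $r/10$, by 1. Sites in the same fine cell are linked, and so are neighbouring sites once $r$ is large.

For linked $x,y$, decompose the unit current from $x$ to $y$ into a random path. By (3.3), this path reaches distance $r/2$ from $x$ with probability at most $1/2$. Conditioning on it not doing so gives a random open path $\gamma_{xy}$ from $x$ to $y$, contained in $\Lambda_{r/2}(x)$, with
$$
\sum_eP(e\in\gamma_{xy})^2\le a/b.\tag{3.4}
$$

*Step 3: a loop around the origin.* If $\mathcal A$ has no open radial crossing, it contains a closed circuit around the origin. The indicator function of the inside of this circuit is admissible, so $\mathcal E=0$ and we are done.

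Otherwise, we claim that $\mathcal A$ contains a loop that winds around the origin and consists of one open stretch, lying in a large cluster, and at most one closed stretch.

If there is no closed radial crossing, take an open circuit. If there is one, exactly two percolation interfaces cross $\mathcal A$: their number is even and positive, and four would give four alternating arms. They cut $\mathcal A$ into two sectors, one lined on both sides by open sites and the other by closed sites. A closed radial crossing of the first sector would again give four arms, so its two linings are joined by an open path. Likewise, the linings of the second sector are joined by a closed path. Connecting these two paths along the linings gives the loop. Its open stretch is connected to a radial crossing, and so lies in a large cluster.

*Step 4: shortening the loop.* Define a *chain* to be a sequence $x_1,\dots,x_k$ of sites of $\mathcal A$ in which consecutive sites are linked, and in which $x_k$ is joined back to $x_1$ either by a link or through the closed stretch of Step 3. Drawing links as straight segments gives each chain a winding number about the origin. By Step 3, some chain has non-zero winding number. Choose such a chain with $k$ minimal.

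If $x_i$ and $x_j$ were linked with $2\le j-i\le k-2$, we could split the chain into $(x_i,\dots,x_j)$ and $(x_1,\dots,x_i,x_j,\dots,x_k)$. Both are shorter, and their winding numbers add up to the original one, contradicting minimality. Each fine cell thus contains at most three terms of the chain, so $k\le3k_2$.

Now replace each link by its random path from Step 2. The resulting random loop lies in $\{4r<|x|<R\}$. Its winding number $\kappa\ne0$ about the origin is that of the chain, because each path stays in a box that contains the corresponding segment but not the origin.

For a triangle $t$, let $\varphi(t)$ be the mean winding number of the random loop about $t$, divided by $\kappa$. Then $\varphi$ is admissible, with $W$ the set of sites of the closed stretch. On an open edge $e$, the quantity $|\nabla\varphi(e)|$ is at most the sum of $P(e\in\gamma_{xy})$ over the links. By (3.4) and the triangle inequality,
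$$
\mathcal E\le(3k_2)^2a/b\le9k_2^2\,\mathcal R.\qquad∎
$$

### 3.3 Proof of Theorem 3.1

By (F2), we can fix $K\ge20$ such that $\pi(5r,Kr/2)\le\frac13K^{-5/4+\varepsilon}$ for all $r$. Apply Proposition 3.4 with $\delta:=\frac13K^{-5/4+\varepsilon}$, and then choose $q$ with $(1-\frac12e^{-T})^q\le\delta$. For some $r_0$ and all $r\ge r_0$, we obtain
$$
\mathbf E\big[X(r)^q\big]\le K^{-5/4+\varepsilon}.
$$

If $D<Kr_0$, set $Y_D:=1$. Otherwise, let $k$ be maximal with $K^kr_0\le D$, and set
$$
Y_D:=\prod_{j=0}^{k-1}X(K^jr_0).
$$
The factors are independent, which gives the moment bound. For an edge $e$ at the origin, $|dV(e)|\le A_1(V)$, and $A_r(V)$ is non-decreasing in $r$. Iterating Proposition 3.2 therefore gives $|dV(e)|\le Y_DA_D(V)$. ∎

## 4. Proof of Theorem 1.1

*Proof of (a).* For $q\ge1$, Theorem 2.1 gives $m_q(L)\ge p_0L^{3/4+c_*2^{-q}}$ for large $L$. For $q<1$, use $M_q\ge M_1$.

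*Proof of (b).* Fix $\varepsilon\in(0,1/2)$ and take $q$ from Theorem 3.1. On $\mathcal C_L$, let $V$ be the voltage of the unit current, taken to be constant on clusters that meet neither electrode.

The current is the mean of a random horizontal crossing. Complete this crossing to a Jordan curve by an arc outside $\Lambda_L$. The winding number of that curve takes two consecutive values, and its mean is a stream function for $V$. Thus $A_L(V)\le1$.

Let $z\in\Lambda_L$ and $D:=L-|z|$, and let $e$ be an edge at $z$. The translate of Theorem 3.1 gives $i_e\le Y_D(z)$, where we put $Y_0:=1$.

Suppose that $D\le L/8$, and let $z'$ be a site of $\partial\Lambda_L$ nearest to $z$. If $i_e>0$, then $z$ lies on an open horizontal crossing. So an open path joins $\partial\Lambda_{2D+1}(z')$ to $\partial\Lambda_L(z')$ within a half-plane. This event is independent of $Y_D(z)$. By (F3),
$$
\mathbf E\big[i_e^q\,\mathbf 1_{\mathcal C_L}\big]\le C(D+1)^{-5/4+\varepsilon}\Big(\frac{D+1}L\Big)^{1/4}.
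$$
The same bound holds for $D>L/8$, since the last factor is then bounded below. There are at most $8L$ sites for each value of $D$, and so
$$
m_q(L)\le CL^{3/4}\sum_{D=0}^L(D+1)^{-1+\varepsilon}\le CL^{3/4+\varepsilon}.
$$
Since $\zeta^+$ is non-increasing, this and (a) prove (b).

*Proof of (c).* By (a) and (b), there is a $q''>q'$ with $\zeta^+(q'')<\zeta^-(q)$. Put $t:=(q'-q)/(q''-q)$. Hölder's inequality gives $m_{q'}\le m_q^{1-t}m_{q''}^{t}$. Hence
$$
\frac{m_{q'}(L)}{m_q(L)}\le\Big(\frac{m_{q''}(L)}{m_q(L)}\Big)^t\le L^{-t(\zeta^-(q)-\zeta^+(q''))+o(1)}.\qquad∎
$$

## 5. Proof of Theorem 1.4

As $M_q^\infty(L)$ is non-increasing in $q$, it suffices to prove the lower bound for each integer $q\ge1$, and the upper bound for a sequence of values of $\varepsilon$. Part (c) then follows from Hölder's inequality as in Section 4. We bound the current from $0$ to $\partial\Lambda_R$ uniformly in large $R$, so the bounds pass to every limit point.

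### 5.1 Upper bound

Fix $\varepsilon\in(0,1/2)$ and take $q$ from Theorem 3.1. Let $|z|\ge8$, $D:=\lfloor|z|/4\rfloor$ and $R>2|z|$. Let $N_z$ be the maximal number of disjoint open paths from $\partial\Lambda_D(z)$ to $\partial\Lambda_{2D}(z)$ within the annulus between them. By RSW and BK, $N_z$ has a uniformly exponential tail under $\mathbf P$. It is independent of $Y_D(z)$.

An open path from $0$ to $\partial\Lambda_R$ meets $\Lambda_{2D}(z)$ in disjoint subpaths with endpoints on $\partial\Lambda_{2D}(z)$. As in Section 4, each subpath has a stream function with oscillation at most one. This function is constant on $\Lambda_D(z)$ unless the subpath meets that box, which at most $N_z$ of the subpaths do. Averaging over the path and applying Theorem 3.1, we get
$$
i_e\le N_zY_D(z)\qquad\text{for every edge $e$ at $z$.}
$$

The right-hand side depends only on the sites with $|z|/2\le|x|\le3|z|/2$. For an event $F$ determined by these sites, independence, RSW and (F1) give
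$$
\mathbf P(F\cap\{0\leftrightarrow\partial\Lambda_R\})\le C\,\mathbf P(F)\,\mathbf P(0\leftrightarrow\partial\Lambda_R),
$$
and so $\nu(F)\le C\mathbf P(F)$. Consequently, the $\nu$-mean of $\sum_{8\le|z|\le L}(N_zY_D(z))^q$ is at most $CL^{3/4+\varepsilon}$. Markov's inequality and the Borel–Cantelli lemma along $L=2^k$ show that, $\nu$-almost surely, $M_q^\infty(L)\le L^{3/4+2\varepsilon}$ for all large $L$.

### 5.2 Lower bound

Fix $q\ge1$ and put $\sigma:=3/4+c_*2^{-q}$. For large $n$, let $z:=(20n,0)$ and $E:=S_n\cap\{\rho(\Lambda_n)\ge n^\sigma\}$. Let $H_n$ be the event that:

* $z+E$ occurs, and both its closed pads have closed horizontal crossings;
* these two crossings are joined by a closed path that follows $\partial\Lambda_{20n}$ within distance $n/4$, goes around the origin, and avoids $\Lambda_{3n}(z)$ except for the closed pads.

This event is determined by the sites with $10n\le|x|\le30n$. On $H_n$, (T) shows that every open path from $0$ to $\partial\Lambda_{40n}$ contains a horizontal crossing of $\Lambda_n(z)$. Therefore
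$$
M_q^\infty(40n)\ge n^\sigma\qquad\text{on }H_n.\tag{5.1}
$$

Add open vertical crossings of the open pads, and open horizontal crossings of $[n,18n]\times[-n/4,n/4]$ and $[22n,40n]\times[-n/4,n/4]$. By Theorem 2.1, (2.2) and RSW, this gives
$$
\mathbf P\big(H_n\cap\{\partial\Lambda_n\leftrightarrow\partial\Lambda_{40n}\}\big)\ge c.\tag{5.2}
$$

Let $O_n$ be the event that both $\{n\le|x|\le2n\}$ and $\{35n\le|x|\le40n\}$ contain open circuits around the origin. Take a finite set $\mathcal I$ of large powers of $100$, and work under $\mathbf P(\,\cdot\mid0\leftrightarrow\partial\Lambda_R)$ with $R$ large. For each $n\in\mathcal I$ such that $O_n$ occurs, consider the region strictly between the innermost circuit of the first annulus and the outermost circuit of the second. Condition on these circuits and on all sites outside these regions.

The configurations in the regions are then independent. Each is distributed as percolation conditioned to connect its two circuits. Any path from $\partial\Lambda_n$ to $\partial\Lambda_{40n}$ contains such a connection, so by (5.2) each region realises $H_n$ with conditional probability at least $c$.

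Let $\Xi$ be the number of $n\in\mathcal I$ for which $O_n$ occurs. The variable $(1-c)^\Xi$ is decreasing, so Harris' inequality and RSW give
$$
\nu\Big(\bigcap_{n\in\mathcal I}H_n^c\Big)\le\mathbf E\big[(1-c)^\Xi\big]\le e^{-c'|\mathcal I|}
$$
for some $c'>0$. Given $\varepsilon\in(0,1)$, let $\mathcal I$ be the set of powers of $100$ in $[L^{1-\varepsilon},L/40]$. The last bound is then summable along $L=2^k$. By the Borel–Cantelli lemma, (5.1) and monotonicity in $L$, we have $\nu$-almost surely
$$
\liminf_{L\to\infty}\frac{\log M_q^\infty(L)}{\log L}\ge(1-\varepsilon)\sigma.
$$
Letting $\varepsilon\downarrow0$ completes the proof. ∎
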